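\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A Blaschke condition for planar ideal flows]
{A Blaschke condition for the unstable spectrum of planar ideal flows.
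Shear flows with prescribed growth rates}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which sets occur as the growth rates of the unstable modes of a smooth
steady solution of the two-dimensional Euler equations.

The real parts of the unstable eigenvalues are always summable, and their sum is bounded
by the $C^{2,\alpha}$ norm of the vorticity. Nothing is assumed about the streamlines, the
stagnation points, or the relation between vorticity and stream function. Conversely,
every summable set of positive numbers is exactly the unstable spectrum of a monotone
$C^\infty$ shear flow in a channel.
\end{abstract}

\maketitle

\section*{Introduction}

Let $D$ be a bounded plane domain with smooth boundary, a periodic channel
$(\R/2\pi\Z)\times(-h,h)$, or a flat rectangular torus. Let $u\in C^1(\overline D)$ be a
steady flow of an ideal fluid in $D$, with vorticity $\Omega=\partial_1u_2-\partial_2u_1$. Thus
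\begin{equation}\label{steady}
\dv u=0,\quad u\cdot\nabla\Omega=0\ \text{ in } D,\qquad u\cdot\nu=0\ \text{ on }\partial D .
\end{equation}
The vorticity equation linearized at $u$ is $\partial_t\omega=L\omega$, where
\begin{equation}\label{L}
L\omega=-u\cdot\nabla\omega-\nabla^\perp\Omega\cdot\nabla G\omega,
\qquad \nabla^\perp=(-\partial_2,\partial_1).
\end{equation}
Here $G=(-\Delta)^{-1}$ is the usual selfadjoint Green operator. The function $G\omega$
vanishes on one component of $\partial D$, and on each of the others it is constant and has
zero flux. On the torus, $G$ inverts $-\Delta$ on functions of mean zero and kills constants.

In $L^2(D)$ the operator $L$ is a compact perturbation of a skew-adjoint one. Its
\emph{unstable spectrum} $\sigma_+(L)=\sigma(L)\cap\{\re\lambda>0\}$ therefore consists of
isolated eigenvalues of finite algebraic multiplicity. Their real parts are the
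\emph{growth rates} of the flow. We ask how many unstable modes a smooth flow can have or,
more exactly, which sets of growth rates are possible. The main result is a necessary
condition.

\begin{theorem}\label{t1}
Let $u$ satisfy \eqref{steady}, and let $\Omega\in C^{2,\alpha}(\overline D)$, $0<\alpha<1$. Then
\begin{equation}\label{main}
\sum_{\lambda\in\sigma_+(L)}\re\lambda\le C(D,\alpha)\,\|\Omega\|_{C^{2,\alpha}},
\end{equation}
where eigenvalues are repeated according to their algebraic multiplicity.
\end{theorem}

In particular, there are $o(1/\eps)$ eigenvalues with $\re\lambda\ge\eps$ as $\eps\to0$.
The next theorem shows that no better decay holds, even for $C^\infty$ shear flows.

\begin{theorem}\label{t2}
Let $D$ be a periodic channel, and let $\Sigma\subset(0,\infty)$ satisfy
$\sum_{\sigma\in\Sigma}\sigma<\infty$. There is a profile $U\in C^\infty[-h,h]$ with $U'>0$
such that $\sigma_+(L)=\Sigma$ for the flow $u=(U(x_2),0)$.
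\end{theorem}

Together the two theorems answer the question.

\begin{corollary}
A set $\Sigma\subset(0,\infty)$ is the set of growth rates of a $C^\infty$ steady flow, in
some $D$ as above, if and only if $\sum_{\sigma\in\Sigma}\sigma<\infty$.
\end{corollary}

\begin{remark}
The norm in \eqref{main} cannot be replaced by that of $C^s$ with $s<2$. Indeed, the flow
$(\sin x_2,0)$ has an unstable Bloch mode with a quasimomentum $\theta_0\notin\Z^2$
\cite{fsv}. The eigenvalue is isolated, so it persists for all quasimomenta near $\theta_0$.
Taking those in $n^{-1}\Z^2$ and rescaling, we see that for large $n$ the flow
$(n^{-1}\sin nx_2,0)$ on $(\R/2\pi\Z)^2$ has at least $cn^2$ eigenvalues with
$\re\lambda\ge c>0$. Its vorticity has $C^s$ norm $O(n^s)$. We do not decide the case $s=2$.
\end{remark}

Earlier bounds on the number of unstable modes concern special flows: shear flows with
conditions on the inflection points (Howard \cite{how}), a single Fourier mode on the torus
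(Latushkin--Li--Stanislavova \cite{lls}), and flows whose vorticity is a strictly monotone
function of the stream function (Lin--Zeng \cite{lz2}). Latushkin--Vasudevan \cite{lv}
describe unstable eigenvalues as zeros of regularized determinants; see
Cao-Labora--Colombo--Dolce--Ventura \cite{ccdv} for a recent instability criterion. As far as
we know, the question was open for general flows.

General operator theory does not reach \eqref{main}. The symmetric part of $L$ has order
$-2$ and singular values $O(1/n)$. Hansmann's inequality \cite{han} then gives
$\sum(\re\lambda)^p<\infty$ for $p>1$ only. To obtain $p=1$ we measure perturbations in a
norm adapted to the vorticity. In that norm, growth comes only from the coupling between
waves that travel in opposite directions along the level curves of $\Omega$, and we prove
that this coupling is of trace class.

Theorem \ref{t2} is proved by placing a narrow defect in Couette flow. Such defects are
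known to cause instability; see Gill \cite{gill}, Balmforth--del-Castillo-Negrete--Young
\cite{bcy} and Lin--Zeng \cite{lz1}. Here the defect is chosen so that the whole dispersion
function is prescribed. This is in the spirit of Pavlov's examples \cite{pav} for complex
Schr\"odinger operators.

\smallskip
We write $\cS_p$ for the Schatten classes, $\|\cdot\|_1$ for the trace norm, and $\C_+$ for
the upper half-plane. Inner products are linear in the first argument. The constants $C$ may
change from line to line.

\section{Abstract version of the Blaschke condition}

Let $A$ and $B$ be selfadjoint operators in a Hilbert space $H$ with commuting spectral
measures. Let $G$ be bounded and selfadjoint, with $\ran G\subset\dom B$. Then $BG$ is
bounded, and we put
\[
T=A+BG,\qquad \dom T=\dom A .
\]
Denote by $P_+$ and $P_-$ the spectral projections of $B$ for $(0,\infty)$ and
$(-\infty,0)$, and let $J=P_+-P_-$. For bounded $X$ and $Y$, the formula $[B,X]=Y$ means that
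\[
\ip{Xf}{Bg}-\ip{XBf}{g}=\ip{Yf}{g},\qquad f,g\in\dom B .
\]
In this sense $[B,G]=BG-(BG)^*$.

We first record two consequences of Heinz's formula for the Sylvester equation; see \cite{br}.

\begin{lemma}\label{heinz}
Let $[B,X]=Y$, and suppose that $Y_0=P_+YP_-\in\cS_1$.
\begin{enumerate}
\item For $\mu>0$, $\ \|\one_{(\mu,\infty)}(B)XP_-\|_1\le\mu^{-1}\|Y_0\|_1$.
\item There is an operator $K=P_+KP_-$ with $\|K\|_1\le\frac12\|Y_0\|_1$ such that
\[
\ip{XP_-|B|^{1/2}f}{P_+|B|^{1/2}f}=\ip{Kf}{f},\qquad f\in\dom|B|^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E_t=e^{-t|B|}$. For $f\in\ran P_-$ and $g\in\ran P_+$, the function
$\ip{XE_tf}{E_tg}$ has derivative $-\ip{Y_0E_tf}{E_tg}$ and tends to zero as $t\to\infty$. So
\[
P_+XP_-=\int_0^\infty E_tY_0E_t\,dt
\]
weakly, which gives (1). For (2), take
\[
K=\int_0^\infty|B|^{1/2}E_t\,Y_0\,|B|^{1/2}E_t\,dt .
\]
Since $\int_0^\infty\||B|^{1/2}E_tf\|^2dt\le\frac12\|f\|^2$, the bound on $K$ for $Y_0$ of
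rank one follows from the Cauchy--Schwarz inequality. The Schmidt expansion of $Y_0$ gives the
general case.
\end{proof}

Assume now that $P_+[B,G]P_-\in\cS_1$, and let $K$ correspond to $X=G$. We use the classical
trace argument for non-real eigenvalues \cite{gk}, but in the norm $\||B|^{-1/2}\omega\|$.
This choice reflects Krein's principle that instability needs modes of opposite signature.

Let $E\subset\dom A$ be a finite-dimensional invariant subspace of $T$, and suppose that the
spectrum of $Z=T|_E$ lies in $\C_+$. For a linear map $V:E\to H$, the equation
\begin{equation}\label{syl}
AF-FZ=V
\end{equation}
has a unique solution $F:E\to\dom A$. Indeed, in a basis that makes $Z$ triangular, $F$ is
found one basis vector at a time by applying resolvents $(A-z)^{-1}$, $z\in\sigma(Z)$. The
inclusion $\iota:E\to H$ is the solution for $V=-BG\iota$.

Let $F$ be the solution for $V=-J|B|^{1/2}G\iota$. This $V$ takes values in $\dom|B|^{1/2}$,
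and the resolvents of $A$ commute with $|B|^{1/2}$. Hence $F$ takes values in
$\dom|B|^{1/2}$, and $|B|^{1/2}F$ solves \eqref{syl} with right side $-BG\iota$. By uniqueness,
\[
|B|^{1/2}F\omega=\omega,\qquad\omega\in E .
\]
In particular, $F$ is injective, and $\omega=P_+\omega+P_-\omega$ on $E$.

Choose a basis $\{\omega_j\}$ of $E$ for which the vectors $f_j=F\omega_j$ are orthonormal. Then
\[
\tr Z=\sum_j\ip{FZ\omega_j}{f_j}
=\sum_j\big(\ip{Af_j}{f_j}+\ip{G\omega_j}{J\omega_j}\big).
\]
Since $A$ and $G$ are selfadjoint,
\[
\im\tr Z=2\sum_j\im\ip{GP_-\omega_j}{P_+\omega_j}=\sum_j\ip{-i(K-K^*)f_j}{f_j}.
\]
As $K=P_+KP_-$, the nonzero eigenvalues of $-i(K-K^*)$ are the nonzero singular values of $K$,
taken with both signs. Therefore $\im\tr Z\le\|K\|_1$. The subspace $E$ was arbitrary, and we
arrive at the following statement.

\begin{theorem}\label{abs}
If $P_+[B,G]P_-\in\cS_1$, then the eigenvalues of $T$ in $\C_+$, counted with algebraic
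multiplicity, satisfy
\[
\sum\im z\le\tfrac12\,\|P_+[B,G]P_-\|_1 .
\]
\end{theorem}

The right side does not involve $A$. This is why no hypothesis on the streamlines will be needed.

\section{Transport, plane waves, and the trace class}

This section contains the proof of Theorem \ref{t1}. We begin on a flat rectangular torus
$\T$, with dual lattice $\Lambda$ and normalized exponentials $e_\xi$, $\xi\in\Lambda$. The
Fourier multiplier with symbol $m$ is denoted by $\Op(m)$. We use repeatedly that the trace norm of
a matrix is at most the sum of the $\ell^2$ norms of its columns, or of its rows.

Let $b$ be a real vector field on $\T$ with
\[
\dv b=0,\qquad\|b\|_{C^{1,\alpha}}\le1 .
\]
Its flow preserves area. Let $B=-ib\cdot\nabla$ be the selfadjoint generator of the
corresponding unitary group in $L^2(\T)$, and let $P_\pm$ be as in Section 1. In the next two
lemmas, constants depend only on $\T$ and $\alpha$.

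\begin{lemma}\label{small}
For $0<\delta\le1$, $\ \int_{\{|b|<\delta\}}|\nabla b|^2\,dx\le C\delta^\alpha$.
\end{lemma}

\begin{proof}
Let $g$ be a component of $b$, and let $g_\delta=\max(-\delta,\min(g,\delta))$. Let $V$ be a
mollification of $\nabla g$ at scale $\delta$. Then $|\nabla g-V|\le C\delta^\alpha$ and
$|\dv V|\le C\delta^{\alpha-1}$, so
\[
\int_{\{|g|<\delta\}}|\nabla g|^2=\int\nabla g_\delta\cdot(\nabla g-V)-\int g_\delta\dv V
\le C\delta^\alpha .\qedhere
\]
\end{proof}

Put $S_{jl}=\partial_jb_l+\partial_lb_j$ and $M_j=\Op(m_j)$, where $m_j(\xi)=i\xi_j/|\xi|^2$
and $m_j(0)=0$. The following estimate is the main step.

\begin{lemma}\label{key}
For $j,l\in\{1,2\}$, $\ \|P_+M_j^*S_{jl}M_lP_-\|_1\le C$.
\end{lemma}

\begin{proof}
Write $s=S_{jl}$. Then $|s|\le2|\nabla b|$, and $s$ is bounded in $C^\alpha$, hence in
$H^\beta$ for $\beta=\alpha/2$.

\emph{Moving $s$ to the left.} The operator $M_j^*sM_l-sM_j^*M_l$ has matrix entries
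\[
\hat s(\xi-\eta)\,\big(\overline{m_j(\xi)}-\overline{m_j(\eta)}\big)\,m_l(\eta),
\]
which vanish for $\eta=0$. Let $\eta\ne0$. If $|\xi|\ge|\eta|/2$, then
\[
|m_j(\xi)-m_j(\eta)|\le C\min\big(|\xi-\eta|\,|\eta|^{-2},\ |\eta|^{-1}\big)
\le C|\xi-\eta|^\beta|\eta|^{-1-\beta}.
\]
So the columns of this part of the matrix have norms at most $C|\eta|^{-2-\beta}$. If
$|\xi|<|\eta|/2$, then $|\xi-\eta|\ge|\eta|/2\ge c(1+|\xi|)$, and the entry is at most
\[
C(1+|\xi|)^{-2-\beta}\,|\xi-\eta|^\beta\,|\hat s(\xi-\eta)| .
\]
So the rows of the remaining part have norms at most $C(1+|\xi|)^{-2-\beta}$. Both bounds are
summable over $\Lambda$. It therefore suffices to estimate $P_+s\Op(m)P_-$, where
$m=\overline{m_j}m_l$.

\emph{Dyadic pieces.} Up to a fixed symbol of finite support, $m=\sum m_R$ over
$R=2,4,8,\dots$, where $m_R$ is supported in $|\xi|\le2R$ and
\[
|m_R|\le CR^{-2},\qquad|\nabla m_R|\le CR^{-3}.
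\]
In particular, $\|\Op(m_R)\|_1\le C$. We shall prove that
\begin{equation}\label{dyad}
\|P_+s\Op(m_R)P_-\|_1\le CR^{-\alpha/16},
\end{equation}
and the lemma will follow by summation. Set
\[
\mu=R^{1/2},\qquad\tau=R^{3/4},\qquad\delta=R^{-1/8}.
\]
Let $s_R$ be a mollification of $s$ at scale $R^{-1/4}$, so that
\[
|s-s_R|\le CR^{-\alpha/4},\qquad|\nabla s_R|\le CR^{1/4}.
\]
In \eqref{dyad} we may replace $s\Op(m_R)$ by $X=s_R\Op(m_R)$. We split
$P_+=\one_{(\mu,\infty)}(B)+Q$, with $Q=\one_{(0,\mu]}(B)$.

\emph{Spectrum above $\mu$.} The entries of $[B,\Op(m_R)]$ are
\[
\big(\hat b(\xi-\eta)\cdot\eta\big)\big(m_R(\eta)-m_R(\xi)\big).
\]
They vanish unless $\min(|\xi|,|\eta|)\le2R$. Since $\dv b=0$, we have
$\hat b(\xi-\eta)\cdot\eta=\hat b(\xi-\eta)\cdot\xi$. Each entry is thus at most
$CR^{-2}|\xi-\eta|\,|\hat b(\xi-\eta)|$. The nonzero entries lie in $O(R^2)$ rows and columns,
each of norm $O(R^{-2})$, so $\|[B,\Op(m_R)]\|_1\le C$. It follows that
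$\|[B,X]\|_1\le CR^{1/4}$, and Lemma \ref{heinz} gives
\begin{equation}\label{high}
\|\one_{(\mu,\infty)}(B)XP_-\|_1\le CR^{-1/4}.
\end{equation}

\emph{Spectrum below $\mu$.} Here we use
\begin{equation}\label{col}
\|QX\|_1\le CR^{-2}\sum_{|\xi|\le2R}\|Q(s_Re_\xi)\| .
\end{equation}
For $|\xi|\le2R$ define functions on $\T$ by
\[
y=b\cdot\xi,\qquad f=\frac{s_R\,y}{y^2+\tau^2},\qquad\rho_\xi=\frac{\tau^2}{y^2+\tau^2}.
\]
Since $B(fe_\xi)=(yf-ib\cdot\nabla f)e_\xi$, we have
\[
s_Re_\xi=B(fe_\xi)+i(b\cdot\nabla f)e_\xi+s_R\rho_\xi e_\xi .
\]
Now $\|QB\|\le\mu$, $|f|\le C/\tau$, and $|\nabla f|\le C(R^{1/4}\tau^{-1}+R\tau^{-2})$. Hence
\begin{equation}\label{wave}
\|Q(s_Re_\xi)\|\le CR^{-\alpha/4}+C\big\||\nabla b|\,\rho_\xi\big\|_{L^2}.
\end{equation}

Suppose that $|b(x)|\ge\delta$. Then one component of $b(x)$ has modulus at least $\delta/2$,
and the sum of $\rho_\xi(x)$ over any lattice line in that direction is at most $C\tau/\delta$.
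Only $O(R)$ such lines meet the disk $|\xi|\le2R$, so
\[
R^{-2}\sum_{|\xi|\le2R}\rho_\xi(x)\le\frac{C\tau}{R\delta}=C\delta .
\]
Where $|b|<\delta$ we use $\rho_\xi\le1$ and Lemma \ref{small}. Altogether,
\[
R^{-2}\sum_{|\xi|\le2R}\big\||\nabla b|\,\rho_\xi\big\|_{L^2}^2\le C\delta^\alpha .
\]
By \eqref{col}, \eqref{wave} and the Cauchy--Schwarz inequality,
$\|QX\|_1\le CR^{-\alpha/16}$. Together with \eqref{high}, this proves \eqref{dyad}.
\end{proof}

\medskip\noindent
{\it Proof of Theorem \ref{t1}.}
Put $b=\nabla^\perp\Omega$. We first check that $b$ is tangent to $\partial D$, that is,
$\partial_t\Omega=0$ for the unit tangent $t$. By \eqref{steady}, this holds on the closure
of the set of boundary points where $u\ne0$. On a boundary arc where $u=0$, the equation
$\dv u=0$ gives $\partial_\nu u=\pm\Omega\,t$. The normal derivative of
$u\cdot\nabla\Omega=0$ then yields $\Omega\,\partial_t\Omega=0$. So $\Omega$ is constant on
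such an arc as well.

The flows of $u$ and $b$ thus preserve $D$ and the area. The flow of $u$ also preserves
$\Omega$, hence the Hamiltonian field $b$, and so the two flows commute. Their generators
\[
A=-iu\cdot\nabla,\qquad B=-ib\cdot\nabla
\]
are selfadjoint in $L^2(D)$ and have commuting spectral measures. We have
$\ran G\subset H^2(D)\subset\dom B$ and $L=-i(A+BG)$. By Theorem \ref{abs}, it remains to prove that
\begin{equation}\label{goal}
\|P_+[B,G]P_-\|_1\le C\|\Omega\|_{C^{2,\alpha}} .
\end{equation}

Regard $D$ as a subset of a torus $\T$, and extend $\Omega$ to $\T$ with a comparable norm.
The extended field $b$ is divergence free, and its flow preserves $D$. So the extended
operator $B$ and its spectral projections commute with $\one_D$, and they restrict to the
original ones. Both sides of \eqref{goal} are homogeneous of degree one in $\Omega$, so it is
enough to bound the left side when $\|b\|_{C^{1,\alpha}(\T)}\le1$.

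Let $\phi=Gf$ and $\psi=Gg$. The functions $b\cdot\nabla\phi$ and $b\cdot\nabla\psi$ belong to
$H^1(D)$, have mean zero, and vanish on $\partial D$. Integration by parts gives
\begin{align*}
\ip{[B,G]f}{g}
&=-i\int_D\Big(\nabla(b\cdot\nabla\phi)\cdot\nabla\bar\psi
+\nabla\phi\cdot\nabla(b\cdot\nabla\bar\psi)\Big)\\
&=-i\sum_{j,l}\int_DS_{jl}\,\partial_l\phi\,\partial_j\bar\psi ,
\end{align*}
since $\int_Db\cdot\nabla(\nabla\phi\cdot\nabla\bar\psi)=0$. In other words,
\[
[B,G]=-i\sum_{j,l}N_j^*S_{jl}N_l,
\]
where $N_j:L^2(D)\to L^2(\T)$ is $\partial_jG$ followed by extension by zero. If $D=\T$, then
$N_j=M_j$, and Lemma \ref{key} finishes the proof.

Otherwise, $N_j-M_j\one_D$ maps $L^2(D)$ boundedly into functions that are harmonic and of
class $H^1$ on each side of $\partial D$. On either side, the inclusion of such functions in
$L^2$ factors through the trace map, the embedding
$H^{1/2}(\partial D)\to H^{-1/2}(\partial D)$, and the Poisson operator. The embedding has
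singular values $O(1/n)$, so $N_j-M_j\one_D\in\cS_{3/2}$. Also $M_j\in\cS_3$. By H\"older's
inequality for Schatten classes,
\[
\|N_j^*S_{jl}N_l-\one_DM_j^*S_{jl}M_l\one_D\|_1\le C .
\]
Since $P_\pm$ commute with $\one_D$, Lemma \ref{key} gives \eqref{goal}.
\hfill$\Box$

\section{Shear flows with a prescribed unstable spectrum}

Let $D$ be the channel, write $y=x_2$, and let $u=(U(y),0)$. The operator $L$ preserves each
Fourier mode $e^{ikx_1}$, $k\in\Z$, and vanishes on the mode $k=0$. For $k\ne0$ and
$c\notin\R$, the number $\lambda=-ikc$ is an eigenvalue on the mode $k$ exactly when the
Rayleigh equation
\begin{equation}\label{ray}
(U-c)(\phi''-k^2\phi)=U''\phi
\end{equation}
has a nonzero solution with $\phi(\pm h)=0$. The equation is even in $k$, so we take $k\ge1$.

We first construct the function that will be the dispersion function for $k=1$. Multiplying a
Blaschke product by a flat outer function is a standard device; see \cite{tw}.

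\begin{lemma}\label{target}
Let $\Sigma$ be as in Theorem \ref{t2}, and let $\eta>0$. There is a real
$q\in C_c^\infty(\R)$ such that
\[
\Phi(c)=1+\int_\R\frac{q(t)}{t-c}\,dt,\qquad c\notin\R,
\]
is bounded, satisfies $\re\Phi\ge-\eta$, and vanishes exactly at the points $\pm i\sigma$,
$\sigma\in\Sigma$.
\end{lemma}

\begin{proof}
In $\overline{\C_+}\setminus\{0\}$ put
\[
\Psi_0(c)=e^{-(i/c)^{1/2}}\prod_{\sigma\in\Sigma}\frac{c-i\sigma}{c+i\sigma},
\qquad\Psi(c)=\frac{c}{c+ia}\,\Psi_0(c),
\]
with the principal root and $a>0$. We have $|\Psi_0(c)|\le e^{-|2c|^{-1/2}}$, and
$\Psi_0\to1$ at infinity. On $\R\setminus\{0\}$ the product is unimodular, and its argument has
derivative $\sum2\sigma/(t^2+\sigma^2)$. Each derivative of the product thus grows at most like
a power of $1/|t|$ as $t\to0$. It follows that $\Psi|_\R\in C^\infty(\R)$, with $\Psi(0)=0$.

As $a\to\infty$, the difference $\Psi(c)-c/(c+ia)$ tends to zero uniformly. Since
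$\re\big(c/(c+ia)\big)\ge0$, we can fix $a$ so that $\re\Psi\ge-\eta/2$.

For large real $t$ we have $\Psi(t)=1+O(|t|^{-1/2})$ and $\Psi'(t)=O(|t|^{-3/2})$. Let
$\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. For large $\rho$ put
\[
\theta(t)=(1-\chi(t/\rho))\arg\Psi(t),\qquad
\Gamma(c)=\frac1\pi\int_\R\frac{\theta(t)}{t-c}\,dt .
\]
Uniformly in $\rho$, the function $\rho^{1/2}\theta(\rho t)$ is $O((1+|t|)^{-1/2})$ and has a
bounded derivative. Hence $\Gamma=O(\rho^{-1/2})$ uniformly in $\C_+$. Moreover,
$\Gamma(i\infty)=0$, and $\Gamma$ has smooth boundary values with imaginary part $\theta$.

For large $\rho$, the function $\Phi=\Psi e^{-\Gamma}$ is therefore bounded, satisfies
$\re\Phi\ge-\eta$, and has the required zeros in $\C_+$. It is real at real points with
$|t|\ge2\rho$. By reflection it extends to the complement of $[-2\rho,2\rho]$, with
$\Phi(\infty)=1$. Cauchy's formula gives the representation, with $q=\pi^{-1}\im\Phi(\cdot+i0)$.
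\end{proof}

Next we write the dispersion function of \eqref{ray} as a Cauchy integral. Given $M>0$, call a
profile $U\in C^2[-h,h]$ \emph{admissible} if
\[
U(0)=0,\qquad U'(0)=1,\qquad\tfrac12\le U'\le2,\qquad|U''|\le M .
\]

\begin{lemma}\label{disp}
For each admissible $U$ and each $k\ge1$ there is a real function $\Theta_k=\Theta_k[U]$ on
$[-h,h]$ with the following properties, where $C=C(k,h,M)$.
\begin{enumerate}
\item For $c\notin\R$, equation \eqref{ray} has a nonzero solution with $\phi(\pm h)=0$ if and
only if $c$ is a zero of
\[
\cD_k(c)=1+\int_{-h}^h\frac{U''(s)\,\Theta_k(s)}{U(s)-c}\,ds .
\]
\item $\|\Theta_k\|_{C^1}\le C$. If $U\in C^n$, $n\ge2$, then $\Theta_k\in C^{n-1}$.
\item $\|\Theta_k[U]-\Theta_k[\tilde U]\|_{L^\infty}\le C\|U''-\tilde U''\|_{L^1}$ for
admissible $U$ and $\tilde U$.
\item For $U(y)=y$, $\ \Theta_k(0)=g_k:=\tanh(kh)/(2k)$.
\end{enumerate}
\end{lemma}

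\begin{proof}
As in Wei--Zhang--Zhao \cite{wzz}, we use the solution that is regular at a critical point
$y=s$. Define $F$ on $[-h,h]^2$ by
\begin{equation}\label{F}
F(y,s)=1+k^2\int_s^y\int_s^t\Big(\frac{U(r)-U(s)}{U(t)-U(s)}\Big)^2F(r,s)\,dr\,dt .
\end{equation}
For fixed $(y,s)$, put $f(\theta)=F(s+\theta(y-s),s)$. Then \eqref{F} becomes $f=1+\cK f$ in
$C[0,1]$, where
\begin{gather*}
\cK f(\theta)=k^2(y-s)^2\int_0^\theta\int_0^t\Big(\frac{r\,d(r)}{t\,d(t)}\Big)^2f(r)\,dr\,dt,\\
d(r)=\int_0^1U'\big(s+\zeta r(y-s)\big)\,d\zeta\in[\tfrac12,2].
\end{gather*}
The squared ratio is at most one, so $\|(1-\cK)^{-1}\|\le\cosh2kh$. In operator norm, $\cK$ is
a Lipschitz function of $U'\in C[-h,h]$, and it is a $C^{n-1}$ function of $(y,s)$ when
$U\in C^n$. The same is then true of $F(y,s)=f(1)$, and $\|F\|_{C^1}\le C$.

Put $\kappa(y,s)=F(y,s)/U'(s)$ and $\varphi(y,s)=(U(y)-U(s))\,\kappa(y,s)$. Differentiating
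\eqref{F} gives
\[
(\partial_y^2-k^2)\varphi=U''(y)\,\kappa,\qquad\varphi(s,s)=0,\qquad\partial_y\varphi(s,s)=1 .
\]
Let $\phi_0(y)=k^{-1}\sinh k(y+h)$, and let $p$ solve the Volterra equation
\begin{equation}\label{p}
p(y)+\int_{-h}^yU''(s)\,\kappa(y,s)\,p(s)\,ds=\phi_0(y).
\end{equation}
For $c\notin\R$ set
\[
\phi(y)=\phi_0(y)+\int_{-h}^y\frac{U''(s)\,p(s)}{U(s)-c}\,\varphi(y,s)\,ds .
\]
Then $\phi(-h)=0$, $\phi'(-h)=1$, and
\[
\phi''-k^2\phi=U''(y)\Big[\frac{p(y)}{U(y)-c}
+\int_{-h}^y\frac{U''(s)\,p(s)}{U(s)-c}\,\kappa(y,s)\,ds\Big].
\]
Multiply by $U(y)-c$, written under the integral as $(U(y)-U(s))+(U(s)-c)$. By \eqref{p}, the
bracket turns into $\phi(y)$. So $\phi$ solves \eqref{ray}, and $\phi(h)=\phi_0(h)\,\cD_k(c)$ with
\[
\Theta_k(s)=p(s)\,\varphi(h,s)/\phi_0(h).
\]
This proves (1).

If $U\in C^n$, then $U''\in C^{n-2}$ and $\kappa\in C^{n-1}$. Successive differentiation of
\eqref{p} shows that $p\in C^{n-1}$ and $\|p\|_{C^1}\le C$, which gives (2). The Volterra
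operator in \eqref{p} has a uniformly bounded kernel. As an operator in $C[-h,h]$ it is a
Lipschitz function of $U''\in L^1$, because
$\|U'-\tilde U'\|_{L^\infty}\le\|U''-\tilde U''\|_{L^1}$. This gives (3). For $U(y)=y$ we have
$p=\phi_0$ and $\varphi=k^{-1}\sinh k(y-s)$, which gives (4).
\end{proof}

We also need the Wiener norm $\|f\|_W=\int|\hat f(\xi)|\,d\xi$, where
$f(v)=\int\hat f(\xi)e^{iv\xi}\,d\xi$. It is submultiplicative, and for $f\in H^1(\R)$ and $c\notin\R$
\begin{equation}\label{wiener}
\Big|\int_\R\frac{f(v)}{v-c}\,dv\Big|\le2\pi\|f\|_W,\qquad
\|f\|_W^2\le C\|f\|_{L^2}\|f'\|_{L^2}.
\end{equation}

\medskip\noindent
{\it Proof of Theorem \ref{t2}.}
The numbers $g_k$ decrease strictly. Fix $\eta>0$ with $(1+\eta)g_2<g_1$, and take $q$ and
$\Phi$ from Lemma \ref{target}. Let $q$ be supported in $[-r,r]$, and put
$M=4\|q\|_{L^\infty}/g_1$. Below, $\eps>0$ is small, and constants do not depend on it. We
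look for an admissible profile with
\begin{equation}\label{fix}
U''\,\Theta_1[U]=U'\,q(U/\eps).
\end{equation}

\emph{Existence of the profile.} Let $I=[-2r\eps,2r\eps]$. Let $\mathcal W$ be the set of real
continuous functions $w$ on $[-h,h]$ that are supported in $I$ and satisfy $|w|\le M$. For
$w\in\mathcal W$, define $U$ by $U''=w$, $U(0)=0$, $U'(0)=1$. Then $U'=1+O(\eps)$, so $U$ is
admissible and $q(U/\eps)$ is supported in $I$. By Lemma \ref{disp},
$\Theta_1[U]=g_1+O(\eps)$ on $I$. Hence
\[
w\mapsto U'\,q(U/\eps)/\Theta_1[U],
\]
taken to be zero outside $I$, maps $\mathcal W$ into itself.

Let $w,\tilde w\in\mathcal W$ and $\|w-\tilde w\|_{L^\infty}=\gamma$. On $I$ we have
\[
|U'-\tilde U'|+|\Theta_1[U]-\Theta_1[\tilde U]|\le C\eps\gamma,\qquad
|U-\tilde U|\le C\eps^2\gamma .
\]
The map thus has Lipschitz constant $O(\eps)$, and its fixed point solves \eqref{fix}. If
$U\in C^n$, then \eqref{fix} and Lemma \ref{disp}(2) give $U''\in C^{n-1}$. Therefore
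$U\in C^\infty$.

\emph{The mode $k=1$.} By \eqref{fix} and the substitution $v=U(s)$,
\[
\cD_1(c)=1+\int_\R\frac{q(v/\eps)}{v-c}\,dv=\Phi(c/\eps).
\]
The non-real zeros of $\cD_1$ are $\pm i\eps\sigma$, $\sigma\in\Sigma$. So the unstable
eigenvalues on the modes $k=\pm1$ form the set $\eps\Sigma$. It remains to exclude the other
modes. In doing so we regard functions of $y$ also as functions of $v=U(y)$.

\emph{Large $k$.} The function $\tilde q=U''/U'=q(v/\eps)/\Theta_1$ satisfies
$\|\tilde q\|_{L^2}\le C\eps^{1/2}$ and $\|\tilde q'\|_{L^2}\le C\eps^{-1/2}$, so
$\|\tilde q\|_W\le C$. Let $\phi\ne0$ solve \eqref{ray} with $c\notin\R$ and $\phi(\pm h)=0$,
and extend it by zero. By \eqref{wiener},
\begin{align*}
2k\|\phi\|_{L^2}\|\phi'\|_{L^2}
&\le\int_{-h}^h\big(|\phi'|^2+k^2|\phi|^2\big)\,dy\\
&=-\int_\R\frac{\tilde q\,|\phi|^2}{v-c}\,dv\le C\|\phi\|_{L^2}\|\phi'\|_{L^2}.
\end{align*}
Hence $k\le k_0$, where $k_0$ does not depend on $\eps$.

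\emph{The modes $2\le k\le k_0$.} On $I$ the ratio $\vartheta_k=\Theta_k/\Theta_1$ has a
uniformly bounded derivative, and $\vartheta_k(0)=g_k/g_1+O(\eps)$. The function
\[
f(v)=q(v/\eps)\big(\vartheta_k(v)-\vartheta_k(0)\big)
\]
satisfies $\|f\|_{L^2}\le C\eps^{3/2}$ and $\|f'\|_{L^2}\le C\eps^{1/2}$. So \eqref{wiener}
gives, uniformly in $c\notin\R$,
\[
\cD_k(c)=1+\int_\R\frac{q(v/\eps)\,\vartheta_k(v)}{v-c}\,dv
=1+\frac{g_k}{g_1}\big(\Phi(c/\eps)-1\big)+O(\eps).
\]
The real part of this expression is at least $1-(1+\eta)g_2/g_1-C\eps$, which is positive for
small $\eps$.

Thus the flow $(U,0)$ has unstable spectrum $\eps\Sigma$. Since $L$ is linear in $u$, the
profile $U/\eps$ has unstable spectrum $\Sigma$.
\hfill$\Box$

\end{document}
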